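# Inclusions between primitive ideals for algebraic Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the inclusion order on the primitive ideals of $U(\mathfrak g)$ for every complex algebraic Lie algebra $\mathfrak g$. The answer is given by closures of torus-fixed parts of coadjoint orbits and by a branching rule for characters of highest weight modules over reductive Lie algebras. As an application, we classify the maximal ideals of $U(\mathfrak g)$.

## 1. Introduction and description of the results

Dixmier's program asks for the primitive ideals of an enveloping algebra and for the inclusions between them. For solvable Lie algebras the inclusions are given by closures of coadjoint orbits, by Mathieu's theorem [Ma]. For semisimple Lie algebras they are given by the Kazhdan–Lusztig order, by work of Joseph and Vogan, see [Vo, Ja1]. For a general algebraic Lie algebra the primitive ideals were classified by Duflo [Du2] and by Moeglin and Rentschler [MR]. They have the form $I(f,P)$, where $f$ is a special linear form and $P$ is a primitive ideal for the reductive part $\mathfrak r$ of its stabilizer. This classification does not compare ideals with different $f$. To our knowledge, no general description of these inclusions has been given.

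The Schrödinger algebra is one of the smallest mixed examples. Dubsky, Lü, Mazorchuk and Zhao [DLMZ] described its primitive ideals of nonzero central charge by splitting off the Weyl algebra. They noted that highest weight modules do not account for the remaining ones. Bavula and Lu [BL] then found the whole spectrum of this algebra.

Here we solve the inclusion problem for all algebraic Lie algebras, in particular for all perfect ones. Suppose that a torus $S$ fixes both $f$ and $f'$, and that a certain closure relation holds between coadjoint orbits of its centralizer. Take the $S$-character of a highest weight module killed by $P'$, multiply it by an explicit ratio of oscillator characters, and expand the result in simple characters of $\mathfrak r$. We call the simple modules which occur *branches*. Theorem 3 says that $I(f',P')\subset I(f,P)$ exactly when $P$ lies in the closure of the set of annihilators of branches, up to conjugation. Thus the order is expressed through the geometry of $\mathfrak g^*$ and the theory of reductive Lie algebras. We also show that $I(f,P)$ is maximal exactly when $P$ is maximal and an explicit union of orbits is closed (Corollary 13).

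The main new ingredient is a fixed point theorem for closures of coadjoint orbits (Proposition 6). We transfer it to ideals by reduction modulo $p$, a method which Premet [Pr] used for primitive ideals in the semisimple case. Limits of subalgebras play a role similar to that of limits of stabilizers in the study of unitary duals, see [Ba].

Section 2 recalls the classification in the form we need. Section 3 defines branches and states the theorem. Section 4 contains the geometry and Section 5 the modular representation theory. Section 6 proves the theorem and gives applications.

## 2. Strata and primitive ideals

### 2.1. Notation

Let $G$ be a connected linear algebraic group over $\mathbb C$ and $U=U(\mathfrak g)$. Gothic letters denote Lie algebras of the corresponding groups. For a cocharacter $\nu$ we put $h_\nu=d\nu(1)$ and write $\mathfrak g_{>0}$, $\mathfrak g_{<0}$ for the sums of the positive and negative weight spaces. A *very general* point is one outside countably many proper closed subsets.

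For reductive $\mathfrak r$, let $L(\lambda)$ be the simple module with highest weight $\lambda$. An ideal kills $L(\lambda)$ if and only if its Harish-Chandra projection vanishes at $\lambda$. Every primitive ideal $P\subset U(\mathfrak r)$ is some $\operatorname{Ann}L(\lambda)$ by [Du1]. Its associated variety $\mathcal V(P)\subset\mathfrak r^*$ is the closure of a nilpotent orbit by [Jo].

### 2.2. Mackey data

The rest of this section is a version of [Du2, MR], with proofs included to fix the normalizations.

Let $\xi\in\mathfrak g^*$, $G_0=G$ and $\mathfrak v_0=0$. Suppose we have a closed subgroup $G_i$ with unipotent radical $N_i$, and a $G_i$-stable ideal $\mathfrak v_i\subset\mathfrak n_i$ on which $\xi$ is $G_i$-invariant. Put $\mathfrak k_i=\ker\xi|_{\mathfrak v_i}$.

- If the center of $\mathfrak n_i/\mathfrak k_i$ is larger than $\mathfrak v_i/\mathfrak k_i$, let $\mathfrak v_{i+1}$ be its preimage.
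- Otherwise, if $\mathfrak n_i/\mathfrak k_i$ has class $c\ge3$, let $\mathfrak v_{i+1}$ be the preimage of the $(c-1)$-st term of its lower central series.
- Otherwise, stop.

In the first two cases $\mathfrak v_{i+1}\supsetneq\mathfrak v_i$ and $\mathfrak v_{i+1}/\mathfrak k_i$ is abelian. We then let $G_{i+1}$ be the stabilizer of $\xi|_{\mathfrak v_{i+1}}$ in $G_i$.

Denote the final terms by $B$, $N$ and $\mathfrak v$. Then $[\mathfrak n,\mathfrak n]\subset\mathfrak v$, and $\xi([\cdot,\cdot])$ is symplectic on $\mathfrak n/\mathfrak v$. Choose a Levi decomposition $B=R\ltimes N$, where $R$ may be disconnected, and an $R$-stable decomposition
$$\mathfrak g=\mathfrak d\oplus\mathfrak r\oplus\mathfrak e\oplus\mathfrak v,\qquad \mathfrak n=\mathfrak e\oplus\mathfrak v.$$
Let $f$ agree with $\xi$ on $\mathfrak v$ and vanish on the other summands. We call $f$, together with these choices, a *datum*. The group $R$ fixes $f$. We embed $\mathfrak r^*$ in $\mathfrak g^*$ using the decomposition. For a maximal torus $T\subset R$ we identify $\mathfrak t^*$ with $(\mathfrak r^*)^T$. The *stratum* of $f$ is $\Xi_f=G(f+\mathfrak v^\perp)$. Objects attached to a second datum $f'$ carry a prime.

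**Lemma 1.**

(i) *The strata are locally closed and partition $\mathfrak g^*$, and $\Xi_f\cong G\times_B(f+\mathfrak v^\perp)$.*

(ii) *For $\eta\in f+\mathfrak v^\perp$ we have $\exp(\mathfrak v)\eta=\eta+\mathfrak b^\perp$.*

(iii) *There is a $B$-equivariant morphism $f+\mathfrak v^\perp\to\mathfrak r^*$ with $f+\zeta\mapsto\zeta$ whose fibers are the $N$-orbits. Hence $G$-orbits in $\Xi_f$ correspond to $R$-orbits in $\mathfrak r^*$, compatibly with closures and codimensions, and $G_{f+\zeta}=R_\zeta\ltimes N_{f+\zeta}$.*

(iv) *We have $(f+\mathfrak v^\perp)^T=N^T(f+\mathfrak t^*)$.*

*Proof.* The chain $(G_i,\mathfrak v_i)$ is canonical and depends only on $\xi|_{\mathfrak v}$. The set $G_i(f+\mathfrak v_{i+1}^\perp)$ is the preimage of an orbit under restriction to $\mathfrak v_{i+1}$. Claim (i) follows by induction.

For $v\in\mathfrak v_{i+1}$, the element $\exp v$ changes $\eta|_{\mathfrak g_i}$ by $-\eta\circ\operatorname{ad}v$. These forms fill $(\mathfrak g_i/\mathfrak g_{i+1})^*$. Since $\exp\mathfrak v$ preserves $\eta|_{\mathfrak b}$, descending induction gives (ii).

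The group $N/\exp\mathfrak v$ acts simply transitively on the extensions of $f|_{\mathfrak v}$ to $\mathfrak n$. With (ii), this gives (iii). The same adjustments made with $T$-fixed vectors give (iv). ∎

### 2.3. Primitive ideals

Put $\mathfrak m_i=\{v-f(v):v\in\mathfrak v_i\}$ and $U_i=U(\mathfrak g_i)/(\mathfrak m_i)$, and let $\mathfrak m$ be the last $\mathfrak m_i$. Let $\mathbf A$ be the Weyl algebra of $\mathfrak e$. The action of $\mathfrak r$ on $\mathfrak e$ is given by symmetrized quadratic elements $\theta(x)\in\mathbf A$. We have an isomorphism
$$U(\mathfrak b)/(\mathfrak m)\cong U(\mathfrak r)\otimes\mathbf A,\qquad x\mapsto x\otimes1+1\otimes\theta(x)+\tfrac12\operatorname{tr}_{\mathfrak g/\mathfrak b}x\quad(x\in\mathfrak r).\tag{2.1}$$
For an ideal $J\subset U(\mathfrak r)$, let $\widetilde J\subset U(\mathfrak b)$ be the preimage of $J\otimes\mathbf A$. Let $I(f,J)$ be the largest two-sided ideal of $U$ contained in $U\widetilde J$.

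**Proposition 2.**

(i) *For every ideal $I\subset U$ there is a unique ideal $I_f\subset U(\mathfrak r)$ with $I+U\mathfrak m=U\widetilde{I_f}$. It is $R$-stable, and $I\subset I(f,J)$ if and only if $I_f\subset J$.*

(ii) *We have $I(f,J)_f=\bigcap_{\gamma\in R}\gamma J$.*

(iii) *The primitive ideals of $U$ are the ideals $I(f,P)$ with $P$ primitive.*

*Proof.* Let $M$ be a $U_{i+1}$-module. The module induced to $\mathfrak g_i$ has associated graded space $\operatorname{Sym}(\mathfrak g_i/\mathfrak g_{i+1})\otimes M$, on which $\mathfrak m_{i+1}$ acts by all partial derivatives. Hence
$$\text{every submodule of the induced module is induced from a submodule of }M.\tag{2.2}$$
So an ideal $I\subset U_i$ determines an ideal $\operatorname{Res}I\subset U_{i+1}$, from which the image of $I$ in $U_i/U_i\mathfrak m_{i+1}$ is induced. Iterating and using the simplicity of $\mathbf A$ gives (i).

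For a $G_{i+1}$-stable ideal $J\subset U_{i+1}$, let $\operatorname{Ind}J$ be the largest $G_i$-stable ideal $I$ with $\operatorname{Res}I\subset J$. Let $C$ be the commutative image of $U(\mathfrak v_{i+1})$ in $U_i$, and let $O\subset\operatorname{Spec}C$ be the $G_i$-orbit of $f|_{\mathfrak v_{i+1}}$. Right multiplication makes $U_i$ an equivariant sheaf on $\operatorname{Spec}C$. Then $\operatorname{Ind}J$ is the kernel of its map to the homogeneous bundle on $O$ whose fiber is the module induced from $U_{i+1}/J$. Taking fibers gives $\operatorname{Res}\operatorname{Ind}J=J$. This proves (ii). It also shows:
$$\text{some }s\in C\text{ vanishing on }\overline O\setminus O\text{ is regular modulo }\operatorname{Ind}J.\tag{2.3}$$

By (2.2), each $I(f,P)$ is primitive. For the converse, recall that primitive ideals are rational and locally closed, and that every prime ideal is an intersection of primitive ones [Di, Mo]. Let $I\subset U_i$ be the intersection of the $G_i$-conjugates of a primitive ideal. By rationality and Rosenlicht's theorem, $I\cap C$ defines the closure of one orbit $O$. A point of $O$ defines the next step of a datum.

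The module $U_i/I$ is torsion-free over $C/(I\cap C)$ and locally free over $O$, so $I=\operatorname{Ind}\operatorname{Res}I$. The operation $\operatorname{Ind}$ preserves intersections and satisfies $(\operatorname{Ind}J)^n\subset\operatorname{Ind}(J^n)$. Thus $I$ is the intersection of the ideals $\operatorname{Ind}\bigcap_{\gamma\in G_{i+1}}\gamma Q$, for primitive $Q\supset\operatorname{Res}I$. By local closedness it equals one of them. Induction on $i$ gives (iii). ∎

## 3. Characters and branches

### 3.1. Formal characters

Let $S\subset G$ be a torus and $\nu$ a cocharacter of $S$ with $\mathfrak g^\nu=\mathfrak g^S$. Call $\mu(h_\nu)$ the *degree* of $\mu\in\mathfrak s^*$. We use rational series $\sum c_\mu e^\mu$ supported on a coset of $\frac12X^*(S)$, with finitely many terms above any given degree. For a datum $f$ with $S\subset R$, put
$$\Delta_f=\prod_\alpha\bigl(e^{\alpha/2}-e^{-\alpha/2}\bigr).$$
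Here $\alpha$ runs, with multiplicities, through the weights of positive degree in the tangent space $\mathfrak g\cdot f$.

### 3.2. Two families of characters

Suppose $S\subset R'$ and put $\mathfrak l'=(\mathfrak r')^S$. Let $Q\subset U(\mathfrak l')$ be primitive and $A=U(\mathfrak l')/Q$. Let $L(Q)$ be the quotient of
$$U(\mathfrak r')\otimes_{U(\mathfrak l'+\mathfrak r'_{>0})}A$$
by the largest submodule which meets $A$ trivially. Its $\mathfrak s$-weight spaces are finitely generated right $A$-modules. Define
$$\operatorname{ch}Q=\sum_\mu\operatorname{rk}L(Q)_\mu\;e^\mu,$$
where $\operatorname{rk}$ is the Goldie rank normalized by $\operatorname{rk}A=1$. Proposition 14 below expresses this series through ordinary characters.

Next suppose $S\subset T\subset R$ and put $\mathfrak l=\mathfrak r^S$. Fix a Borel subalgebra of $\mathfrak r$ containing $\mathfrak t+\mathfrak r_{>0}$, and let $\Phi$ be the set of positive roots of $\mathfrak l$. For $\mu\in\mathfrak s^*$, take a very general $\lambda\in\mathfrak t^*$ with $\lambda|_{\mathfrak s}=\mu$ and set
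$$\ell^T(\lambda)=\operatorname{ch}L(\lambda)\prod_{\alpha\in\Phi}(1-e^{-\alpha}),\qquad \ell(\mu)=\ell^T(\lambda)|_{\mathfrak s}.$$
No coroot of $\mathfrak l$ lies in $\mathfrak s$. Hence all $\mathfrak l$-composition factors of $L(\lambda)$ are Verma modules, and $\ell^T(\lambda)$ counts them. It is supported on the translates of $\lambda$ by weights of $U(\mathfrak r_{<0})$. In particular, $\ell(\mu)$ equals $e^\mu$ plus terms of lower degree. So every series has a unique expansion in the $\ell(\mu)$.

### 3.3. The main theorem

Fix a primitive ideal $I=I(f',P')$, a datum $f$ and a maximal torus $T\subset R$. A *frame* consists of:

- a subtorus $S\subset T$, with $\nu$ and a Borel subalgebra of $\mathfrak r$ as above;
- a $G$-conjugate of $(f',P')$, denoted by the same letters, for which $S\subset R'$;
- a primitive ideal $Q\subset U(\mathfrak l')$ with $P'L(Q)=0$.

These are subject to the condition
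$$f+(\mathfrak t/\mathfrak s)^*\ \subset\ \overline{G^S\bigl(f'+\mathcal V(Q)\bigr)}.\tag{3.1}$$
Given a frame, define numbers $m_\mu$ by
$$\frac{\Delta_f}{\Delta_{f'}}\operatorname{ch}Q=\sum_\mu m_\mu\,\ell(\mu).\tag{3.2}$$
The *branches* of the frame are the $\mathfrak r$-modules $L(\lambda)$ with $m_{\lambda|_{\mathfrak s}}\ne0$. Let $K$ be the intersection of the $R$-conjugates of the annihilators of all branches of all frames. If there are no frames, then $K=U(\mathfrak r)$.

**Theorem 3.** *For every primitive ideal $P\subset U(\mathfrak r)$,*
$$I(f',P')\subset I(f,P)\quad\Longleftrightarrow\quad K\subset P.$$

The proof is given in Section 6. It also shows that finitely many frames suffice to define $K$.

## 4. Closures of coadjoint orbits

### 4.1. Limits of subalgebras

**Lemma 4.** *Let $\mathcal C$ be the closure, in the Grassmannian, of the conjugacy class of an algebraic subalgebra of $\mathfrak g$.*

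(i) *Every $\mathfrak c\in\mathcal C$ is algebraic.*

(ii) *For any cocharacter $\nu$, the condition $h_\nu\in\mathfrak c$ is open and closed on the fixed locus $\mathcal C^\nu$.*

*Proof.* Embed $G$ in $GL_n$. We use Chevalley's criterion that a subalgebra is algebraic exactly when it contains all replicas of its elements [Ch].

Let $\mathfrak c(t)$ be a formal arc of subalgebras with algebraic generic member. Lift $z\in\mathfrak c(0)$ to $z(t)\in\mathfrak c(t)\cap\mathfrak g[[t]]$. By Hensel's lemma, the spectral projections $e_a$ of $z$ lift to idempotents $e_a(t)$ which are polynomials in $z(t)$. For any $\mathbb Q$-linear $\varphi:\mathbb C\to\mathbb C$, the element $\sum\varphi(a)e_a(t)$ is a replica of $z(t)$, because taking residues of eigenvalues is $\mathbb Q$-linear. So it lies in $\mathfrak c(t)$, and $\sum\varphi(a)e_a\in\mathfrak c(0)$. This proves (i), over any algebraically closed field of characteristic zero.

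For (ii), take an arc in $\mathcal C^\nu$ and $z=h_\nu$. We may choose $z(t)$ commuting with $h_\nu$. Commuting idempotents which are congruent modulo $t$ are equal, so $h_\nu=\sum a\,e_a(t)\in\mathfrak c(t)$. This proves openness, and closedness is clear. ∎

### 4.2. Rulings

Fix $\xi\in\mathfrak g^*$. Let $X$ be the normalization of $\overline{G\xi}$ in the function field of $G/G_\xi^\circ$. It is an affine $G$-variety with open orbit $G/G_\xi^\circ$ and a finite map $\pi:X\to\mathfrak g^*$.

For $x\in X$, let $\mathfrak b_x$ and $\mathfrak v_x$ be attached to $\pi(x)$ as in Subsection 2.2. Let $\Gamma_x$ be the closure of $G(x,\mathfrak b_x)$ in the product of $X$ with the Grassmannian.

**Lemma 5.**

(i) *If $(z,\mathfrak c)\in\Gamma_x$, then $\pi$ has a section over $\pi(z)+\mathfrak c^\perp$ passing through $z$.*

(ii) *Suppose that $z=\lim_{t\to0}\nu(t)x$ exists, and that $\pi(z)$ and $\pi(x)$ lie in different strata. Then $(z,\mathfrak c)\in\Gamma_x$ for some $\nu$-stable $\mathfrak c$ with $h_\nu\notin\mathfrak c$.*

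*Proof.* Subgroups of unipotent groups are connected. So by Lemma 1(ii), $\pi$ maps $\exp(\mathfrak v_x)x$ isomorphically onto $\pi(x)+\mathfrak b_x^\perp$. This proves (i) on the orbit $G(x,\mathfrak b_x)$. Any other point of $\Gamma_x$ is the limit of a curve $g(t)(x,\mathfrak b_x)$. The corresponding affine spaces form a smooth variety over the curve with its limit point added. The map from this variety to $\mathfrak g^*$ lifts generically to $X$, and hence everywhere, since $\pi$ is finite.

For (ii), put $\mathfrak c=\lim\nu(t)\mathfrak b_x$. If $h_\nu\in\mathfrak c$, then $\mathfrak b_x$ contains an element of $h_\nu+\mathfrak g_{>0}$. This element equals $wh_\nu$ for some $w\in\exp\mathfrak g_{>0}$. So $w\nu w^{-1}$ preserves the closed set $\pi(x)+\mathfrak v_x^\perp$. But $w\nu(t)w^{-1}x$ tends to $wz$. Thus $\pi(z)$ lies in the stratum of $\pi(x)$, a contradiction. ∎

### 4.3. Fixed points

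Let $X^\circ\subset X$ be the preimage of the stratum of $\xi$. Let $f$ be any datum and $T\subset R$ a maximal torus. For a subtorus $S\subset T$ put
$$\mathcal A_S=\{\eta\in(f+\mathfrak v^\perp)^T:\eta|_{\mathfrak s}=0\}=N^T\bigl(f+(\mathfrak t/\mathfrak s)^*\bigr).$$

**Proposition 6.** *For every $y_0\in\pi^{-1}(f)$ there are a subtorus $S\subset T$ and an irreducible closed subset $W\ni y_0$ such that*
$$\pi(W)=\mathcal A_S\qquad\text{and}\qquad W\subset\overline{(X^\circ)^S}.$$

*Proof.* Choose $S$ of minimal dimension such that some component $W$ of $\pi^{-1}(\mathcal A_S)$ contains $y_0$ and maps onto $\mathcal A_S$. The torus $T$ has this property, so $S$ exists. As $\pi$ is finite, $T$ fixes $W$ pointwise. Let $y\in W$ be very general. We must show that $y\in\overline{(X^\circ)^S}$.

*Step 1. If $(y,\mathfrak c)\in\Gamma_x$ for some $x$, and a cocharacter $\nu$ of $S$ stabilizes $\mathfrak c$, then $h_\nu\in\mathfrak c$.*

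The closure of $T\mathfrak c$ contains a $T$-fixed point. By Lemma 4(ii), we may therefore assume that $\mathfrak c$ is $T$-stable. By Lemma 4(i), $\mathfrak c\cap\mathfrak t$ is the Lie algebra of a subtorus $S_0$. The elements of $\mathfrak v^T$ are nilpotent and commute with $\mathfrak t$. So Jordan decomposition in $\mathfrak c$ gives $(\mathfrak c+\mathfrak v)\cap\mathfrak t=\mathfrak s_0$. Hence the $T$-fixed forms vanishing on $\mathfrak c+\mathfrak v$ restrict onto $(\mathfrak t/\mathfrak s_0)^*$.

Put $S_1=(S\cap S_0)^\circ$. By Lemma 5(i), some component $W_1$ of $\pi^{-1}(\mathcal A_{S_1})$ contains $y$, and its image in $\mathfrak t^*$ contains $\pi(y)|_{\mathfrak t}+(\mathfrak t/\mathfrak s_0)^*$. There are countably many pairs $(S_0,W_1)$. Since $y$ is very general, the same pair has this property for a dense set of points of $W$. So $W_1\supset W$ and $W_1$ dominates $(\mathfrak t/\mathfrak s_1)^*$. As $W_1$ is $N^T$-stable and $\pi$ is closed, $\pi(W_1)=\mathcal A_{S_1}$. Minimality gives $S\subset S_0$, which proves Step 1.

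Moving $y$ by $N^T$, assume that $\pi(y)=\eta=f+\sigma$ with $\sigma\in(\mathfrak t/\mathfrak s)^*$. Put $Z=R_\sigma^\circ$. As $\sigma$ is general, the coroots of $Z$ lie in $\mathfrak s$. Thus $H=S\cdot[Z,Z]$ is a connected reductive group with maximal torus $S$, and it fixes $y$.

By Lemma 1(iii), the tangent space of $\Xi_f$ at $\eta$ is $\mathfrak g\cdot\eta\oplus\mathfrak z^*$. Choose an $H$-stable affine subspace $\Sigma\supset\eta+\mathfrak z^*$ complementary to $\mathfrak g\cdot\eta$. By transversality,
$$\Sigma\cap\Xi_f=\eta+\mathfrak z^*\quad\text{near }\eta.\tag{4.1}$$
The map $G\times\pi^{-1}(\Sigma)\to X$ is smooth at $(1,y)$. So some irreducible component $Y\ni y$ of $\pi^{-1}(\Sigma)$ meets the open orbit. It is $H$-stable. Let $q:Y\to Y/\!/H$ be the quotient map and put $\rho(x)=\pi(x)|_{\mathfrak h}$.

*Step 2. The fiber of $(\rho,q)$ through $y$ is $\{y\}$.*

Let $x$ lie in this fiber. By the Hilbert–Mumford criterion [Ke], after $H$-conjugation we have $\nu(t)x\to y$ for a cocharacter $\nu$ of $S$. Step 1 and Lemma 5(ii) give $\pi(x)\in\Xi_f$. Then (4.1) gives $\pi(x)-\eta\in\mathfrak z^*$. This form has only positive $\nu$-weights, so it vanishes on $\mathfrak t$. It also vanishes on $\mathfrak h$, and $\mathfrak z=\mathfrak t+\mathfrak h$. Thus $\pi(x)=\eta$. So $x$ is $\nu$-fixed, and $x=y$.

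*Step 3. Some component $Y_0$ of $Y^S$ contains $y$ and maps onto $Y/\!/H$.*

The locus where $(\rho,q)$ is not quasi-finite is closed and $H$-stable, and it misses $y$. Hence its image under $q$ is closed and misses $q(y)$. Consider a closed orbit $Hx$ outside this locus. The group $H_x$ is reductive by Matsushima's criterion, and it has finite index in $H_{\rho(x)}$. Therefore $\rho(x)$ is semisimple, and $H_x$ contains a maximal torus of $H$.

It follows that $Y^S\to Y/\!/H$ is dominant. It is finite by Luna's theorem [Lu], as $S$ has finite index in its normalizer. So some component $Y_0$ maps onto $Y/\!/H$. Points fixed by a maximal torus have closed orbits, so the only point of $Y_0$ over $q(y)$ is $y$.

*Step 4. The set $Y_0\cap X^\circ$ is dense in $Y_0$.*

Suppose not. Then a general $z\in Y_0$ lies outside $X^\circ$, and the fiber of $q$ through $z$ contains a point $x$ of the open orbit. By Hilbert–Mumford, after conjugating $x$ we have $\nu(t)x\to z$ for a cocharacter $\nu$ of $H_z$. We may take $\nu$ in $S$.

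By Lemma 5(ii), $z$ lies in the projection of
$$\{(z',\mathfrak c)\in\Gamma_x:\mathfrak c\text{ is }\nu\text{-stable},\ h_\nu\notin\mathfrak c\}.$$
This projection depends only on $\nu$, and it is closed by Lemma 4(ii). There are countably many $\nu$, so one of these projections contains $Y_0$. It then contains $y$, contrary to Step 1. ∎

Suppose now that $\xi=f'+\zeta$ with $\zeta\in(\mathfrak r')^*$ nilpotent. Then $X^\circ$ has finitely many $G$-orbits, so $(X^\circ)^S$ has finitely many $G^S$-orbits. Hence
$$W\subset\overline{G^Sx_0}\quad\text{for some }x_0\in(X^\circ)^S.\tag{4.2}$$
By the description of stabilizers in Lemma 1(iii), we can conjugate the datum $f'$ so that
$$S\subset R',\qquad \pi(x_0)=f'+\zeta_0,\qquad \zeta_0\in(\mathfrak l')^*.\tag{4.3}$$

## 5. Reduction modulo $p$

### 5.1. Conventions

Any finite collection of the objects above is defined over a finitely generated ring $\mathfrak o\subset\mathbb C$. A *reduction* is a base change along $\mathfrak o\to\mathbb F_p\subset k$, where $k$ is algebraically closed of infinite transcendence degree. It is essential that the image be the prime field. We mark reductions by the index $k$ when needed.

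A statement holds for *almost all reductions* if it holds for all reductions of a suitably enlarged $\mathfrak o$. Every such ring maps to a number field, and hence to $\mathbb F_p$ for infinitely many $p$. So a complex number which vanishes in almost all reductions is zero.

Finitely many given facts about orbits, stabilizers, closures, irreducibility and normality persist in almost all reductions. By generic freeness of associated graded modules, so does the exactness of finitely many sequences of finitely generated modules over enveloping algebras. We always take $p$ large.

A module has *$p$-character* $\chi$ if each $x^p-x^{[p]}$ acts by $\chi(x)^p$. We refer to [Ja2] for the basic theory.

### 5.2. Degenerations of modules

In this subsection all groups are over $k$. Let $H\subset G$ be a connected closed subgroup and $M$ a finite dimensional $\mathfrak g$-module with $p$-character $\xi$. A simple module is an *$H$-degeneration* of $M$ if it is killed by $\bigcap_{h\in H}\operatorname{Ann}(hM)$. This relation is transitive.

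Let $h\in H(k((t)))$ be such that $h\xi$ has a limit at $t=0$. Since $U$ is finite over its $p$-center, $hM$ has a $\mathfrak g$-stable $k[[t]]$-lattice. We call its special fiber a *limit* of $hM$. Define $\pi:X\to\mathfrak g^*$ as in Subsection 4.2, with $H$ in place of $G$, and let $x$ be the base point of the open orbit.

**Lemma 7.** *There is an $H$-equivariant assignment $y\mapsto M_y$ of semisimple modules with $p$-character $\pi(y)$ to the points of $X$, such that:*

(i) *if $hx\to y$, then $M_y$ is the semisimplification of any limit of $hM$;*

(ii) *for any ideal, the set of $y$ for which it kills $M_y$ is closed;*

(iii) *the $H$-degenerations of $M$ are the constituents of the modules $M_y$.*

*Proof.* For $u\in U$, the coefficients of the characteristic polynomial of $u$ on $hM$ are regular functions of $h$. They descend to $H/H_\xi^\circ$, because a connected group fixes each of the finitely many simple modules with $p$-character $\xi$. They are integral over $k[X]$, because $u$ is integral over the $p$-center. By normality they lie in $k[X]$.

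Every $y$ is the limit of some arc $hx$. So (i) defines $M_y$, by the Brauer–Nesbitt theorem. An ideal kills $M_y$ exactly when all its elements act nilpotently, which gives (ii).

By (ii), the constituents of $M_y$ are degenerations. Conversely, let $D\subset\operatorname{End}M\otimes k[H]$ be generated by $k[X]$ and the image of $U$. It is a finite central extension of $U/\bigcap\operatorname{Ann}(hM)$. By lying over, any degeneration $L$ extends to a simple $D$-module, on which $k[X]$ acts through a point $y$. By Cayley–Hamilton, each element of $\operatorname{Ann}M_y$ is nilpotent on $L$. So $L$ occurs in $M_y$. ∎

### 5.3. Simple modules

**Lemma 8.** *Let $P$ be a primitive ideal for a reductive Lie algebra. For almost all reductions, the $p$-characters of the simple modules killed by $P_k$ form $\mathcal V(P)_k$. These modules fall into finitely many conjugacy classes.*

*Proof.* The infinitesimal character of $P_k$ is given by an $\mathbb F_p$-rational weight $\lambda$. The semisimple part of the $p$-character is determined by $\lambda^p-\lambda=0$, see [Ja2]. So the support of $U_k/P_k$ over the $p$-center is a closed union of nilpotent orbits. It therefore equals its asymptotic cone, which is $\mathcal V(P)_k$. There are finitely many nilpotent orbits, and each $p$-character has finitely many simple modules. ∎

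Let $f$ be a datum, and let $\mathbf M$ be the simple $\mathbf A_k$-module killed by the $p$-th powers of $\mathfrak e$. Let $M$ be an $\mathfrak r_k$-module with $p$-character $\zeta$. Then (2.1) makes $M\otimes\mathbf M$ a $\mathfrak b_k$-module with $p$-character $(f+\zeta)|_{\mathfrak b}$. Let $F(M)$ be the induced $\mathfrak g_k$-module with $p$-character $f+\zeta$. We write $F'$ for the functor attached to $f'$.

**Proposition 9.** *Fix $f$ and an ideal $I\subset U$. For almost all reductions:*

(i) *the simple modules with $p$-character $f+\zeta$ are the $F(M)$ with $M$ simple of $p$-character $\zeta$;*

(ii) *$I_k$ kills $F(M)$ if and only if $(I_f)_k$ kills $M$;*

(iii) *if $I=I(f,P)$ with $P$ primitive, then the simple modules killed by $I_k$ are the $G$-degenerations of the $F(M)$ with $M$ simple and killed by $P_k$.*

*Proof.* On a simple $U_i$-module with the given $p$-character, $\mathfrak m_{i+1}$ acts by commuting nilpotent operators. So the module contains a simple $U_{i+1}$-module. It is induced from the latter, because the proof of (2.2) also works for truncated polynomial rings. With (2.1), this gives (i).

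A two-sided ideal kills $F(M)$ exactly when it kills the generating subspace $M\otimes\mathbf M$. So (ii) follows by reducing the equality $I+U\mathfrak m=U\widetilde{I_f}$.

By (ii), the degenerations in (iii) are killed by $I_k$. For the converse, let $I_i\subset U_i$ be the successive restrictions of $I$, so that $I_i=\operatorname{Ind}I_{i+1}$. Call a $U_i$-module *standard* if it is induced, with some $p$-character, from $M\otimes\mathbf M$ with $M$ as in (iii). We prove the following by descending induction:

*A $G_i$-stable ideal $\mathfrak a\subset(U_i)_k$ which kills all standard modules kills all simple $(U_i/I_i)_k$-modules.*

At the last step, all these simple modules are $B$-conjugate to standard ones.

For the inductive step, take $s$ from (2.3). Then $s^p$ is central and regular in $(U_i/I_i)_k$, so it lies in no minimal prime. It is therefore enough to treat simple modules on which $s^p\ne0$. Up to conjugation, such a module is induced from a simple $(U_{i+1}/I_{i+1})_k$-module.

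For a $U_{i+1}$-module $M'$ with a $p$-character, all extensions of this $p$-character to $\mathfrak g_i$ are conjugate under $\exp\mathfrak v_{i+1}$. So $\mathfrak a$ kills one reduced induced module exactly when it kills the full induced module. This means that $M'$ is killed by the ideal $\mathfrak a'$ generated by the coefficients of $\mathfrak a$ in the free right $U_{i+1}$-module $U_i/U_i\mathfrak m_{i+1}$. The ideal $\mathfrak a'$ is $G_{i+1}$-stable and kills the standard modules. The inductive hypothesis for $\mathfrak a'$ completes the step.

Claim (iii) follows from the case $i=0$ and the finiteness in Lemma 8. ∎

### 5.4. Characters

Fix a frame. Let $\Lambda$ be the coset of $\frac12X^*(S)$ containing the weights of $L(Q)$. A *graded* module is graded by $\Lambda$, with $\mathfrak s$ acting in degree $\mu$ by the reduction of $\mu$. Simple modules with $S$-fixed $p$-character admit an $X^*(S)$-grading, unique up to shift.

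Recall that $A=U(\mathfrak l')/Q$. Call a simple $A_k$-module $E$ *typical* if
$$\operatorname{ch}\bigl(L(Q)_k\otimes_{A_k}E\bigr)=\dim E\cdot\operatorname{ch}Q.$$

**Lemma 10.** *For almost all reductions, every simple $A_k$-module is a degeneration of a typical one under $(R'^{\circ})^S$.*

*Proof.* Let $C$ be a finitely generated right $A$-module. We claim that for almost all reductions, and for $E$ in a dense open set of simple modules,
$$\operatorname{Tor}_1^{A_k}(C_k,E)=0,\qquad \dim C_k\otimes_{A_k}E=\operatorname{rk}C\cdot\dim E.\tag{5.1}$$

Take the first two matrices of a free resolution of $C$. Over the Goldie quotient ring, a direct sum of copies of each is equivalent to a matrix $\operatorname{diag}(1,0)$. Clearing denominators gives identities involving finitely many regular square matrices over $A$. These remain regular over $A_k$, and hence modulo each minimal prime [McR, 4.1.3]. In a prime ring finite over its center, a regular element divides a nonzero central element. So these matrices are invertible on a dense open set of simple modules. On that set the normalized ranks in the resolution are preserved, which gives (5.1).

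Now work over $\mathfrak o$. Filter $L(Q)$ by the PBW monomials $u$ of $U(\mathfrak r'_{<0})$, ordered by length and then lexicographically. The subquotients are modules $A/\mathfrak a_u$, where the right ideals satisfy $\mathfrak a_u\subset\mathfrak a_{uw}$. By Dickson's lemma and noetherianity, only finitely many different $\mathfrak a_u$ occur. So the whole filtration survives almost all reductions, and (5.1) shows that typical modules are dense. The claim follows from Lemma 8. ∎

Call $\sigma\in(\mathfrak t/\mathfrak s)_k^*$ *generic* if its coordinates are algebraically independent over $\mathbb F_p$. The simple $\mathfrak r_k$-modules with this $p$-character are the highest weight modules $L_k(\lambda)$ with $\lambda^p-\lambda=\sigma^p$. Each such $\lambda$ is a generic point of an affine space $\{\lambda|_{\mathfrak s}=\mu\}$ defined over $\mathbb F_p$.

The form $\sigma$ is regular semisimple on $\mathfrak l$. So the $\mathfrak l$-composition factors of $L_k(\lambda)$ are baby Verma modules, and its $T$-graded character is
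$$\ell_k^T(\lambda)\prod_{\alpha\in\Phi}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}.\tag{5.2}$$
Here $\ell_k^T(\lambda)$ is a finite sum, supported on translates of $\lambda$ by weights of $U(\mathfrak r_{<0})$. Let $\ell_k(\mu)$ be its restriction to $\mathfrak s$, with the highest weight placed in degree $\mu\in\Lambda$. Generic points are Galois conjugate, so this depends only on $\mu$. It equals $e^\mu$ plus terms of lower degree.

Let $\Lambda_K$ be the set of $\mu\in\Lambda$ for which $K_k$ kills the corresponding generic modules $L_k(\lambda)$. It is stable under $pX^*(S)$, and $\ell_k(\mu+p\kappa)=e^{p\kappa}\ell_k(\mu)$.

**Lemma 11.**

(i) *Given $\mu$ and a degree, for almost all reductions $\ell_k(\mu)$ and $\ell(\mu)$ agree above that degree.*

(ii) *For almost all reductions the following holds simultaneously for all $\mu$ with $m_\mu\ne0$: the expansion of $\ell(\mu)$ in the series $\ell_k(\mu_1)$ involves only $\mu_1\in\Lambda_K$.*

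*Proof.* By the descriptions of the supports, the coefficients in (i) are determined by finitely many weight multiplicities. These are generic ranks of Shapovalov matrices on $\{\lambda|_{\mathfrak s}=\mu\}$, and they survive almost all reductions.

For (ii), extend $\mu$ to $\lambda$ using coordinates algebraically independent over $\mathfrak o$. Extend the reduction to a place which sends them to algebraically independent elements of $k$. Over its valuation ring, the highest weight vector of $L(\lambda)$ generates a lattice with free weight spaces. The reduction of this lattice is killed by $K_k$ and has the same character as $L(\lambda)$. So $\operatorname{ch}L(\lambda)$ is a sum of characters of modules $L_k(\lambda+\gamma)$ killed by $K_k$.

Multiplying by $\prod_{\alpha\in\Phi}(1-e^{-\alpha})$ and using (5.2), we get
$$\ell^T(\lambda)=\sum_\gamma b_\gamma\,\ell_k^T(\lambda+\gamma),$$
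where $b_\gamma\ne0$ only if $K_k$ kills $L_k(\lambda+\gamma)$. By triangularity, each degree contains finitely many such $\gamma$. Now restrict to $\mathfrak s$. ∎

Put $\Pi_f=\prod(1-e^{-p\alpha})$, with $\alpha$ as in $\Delta_f$. The weights of $\mathfrak g\cdot f$ are those of $\mathfrak g/\mathfrak b\oplus\mathfrak e\oplus(\mathfrak g/\mathfrak b)^*$. By (2.1), each weight $\alpha$ of $\mathfrak g/\mathfrak b$, and each pair $\pm\alpha$ in $\mathfrak e$, contributes the factor $e^{\alpha/2}(1+e^\alpha+\dots+e^{(p-1)\alpha})$ to $\operatorname{ch}F(M)$. After shifting the grading by an element of $\frac p2X^*(S)$, we obtain
$$\operatorname{ch}F(M)=p^a\,\frac{\Pi_f}{\Delta_f}\operatorname{ch}M,\tag{5.3}$$
with $a$ independent of $M$.

Let $E$ be typical with $p$-character $\zeta$. The graded composition factors $M$ of $L(Q)_k\otimes E$ have $p$-character $\zeta$ and are killed by $P'_k$. Suppose that $h\in G^S(k((t)))$ and $h(f'+\zeta)\to f+\sigma$ with $\sigma$ generic. Choose graded limits of all the modules $hF'(M)$. By Proposition 9(i), their constituents have the form $F(L_k(\lambda))$. Let $n_\mu$ be the total number of those for which the highest weight of $L_k(\lambda)$ is placed in degree $\mu$.

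**Lemma 12.** *For some rational $c>0$,*
$$\sum_\mu n_\mu\,\ell_k(\mu)=c\,\frac{\Pi_{f'}}{\Pi_f}\sum_\mu m_\mu\,\ell(\mu).$$

*Proof.* Limits preserve graded characters. Apply (5.3) to $F$ and $F'$, sum over $M$, and use typicality and (3.2). ∎

## 6. Inclusions and maximal ideals

### 6.1. Proof of Theorem 3: branches give inclusions

By Proposition 2(i), it is enough to show that $I_f$ kills every branch. Fix a frame, a weight $\mu$ with $m_\mu\ne0$, and an element $u\in I_f$. Pass to a reduction and choose a generic $\sigma$.

By (3.1), we have $f+\sigma\in\overline{G^S(f'+\zeta)}$ for some $\zeta\in\mathcal V(Q)_k$. By Lemmas 8 and 10, we may take $\zeta$ to be the $p$-character of a typical module. Choose an arc $h$ with $h(f'+\zeta)\to f+\sigma$.

Only finitely many terms of (3.2) have degree at least that of $\mu$. For large $p$, the factor $\Pi_{f'}/\Pi_f$ does not affect this range. So Lemmas 11(i) and 12 give $n_\mu=c\,m_\mu\ne0$ for almost all reductions.

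The ideal $I_k$ kills each $F'(M)$, and hence the limits. By Proposition 9(ii), $u$ kills some $L_k(\lambda)$ with $\lambda$ generic in $\{\lambda|_{\mathfrak s}=\mu\}$. So the Harish-Chandra projection of $u$ vanishes on this affine space in almost all reductions, and therefore over $\mathbb C$. Thus $I_f$ kills every $L(\lambda)$ with $\lambda|_{\mathfrak s}=\mu$. As $I_f$ is $R$-stable, $I_f\subset K$.

### 6.2. Proof of Theorem 3: all inclusions arise from branches

Suppose that $I\subset I(f,P)$, and write $P=\operatorname{Ann}L(\lambda_0)$.

We first make finitely many choices over $\mathbb C$. For a representative $\zeta$ of each nilpotent orbit in $(\mathfrak r')^*$, form the variety $X$ for $\xi=f'+\zeta$. For each $y_0\in\pi^{-1}(f)$, choose $S$, $W$, $x_0$, a conjugate of $f'$, and $\zeta_0$ as in Proposition 6, (4.2) and (4.3). Choose also $\nu$ and a Borel subalgebra as in Section 3.

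For each of the finitely many $R'$-conjugates $\gamma P'$, take its image under the projection $U(\mathfrak r')\to U(\mathfrak l')$ along $\mathfrak r'_{<0}U(\mathfrak r')+U(\mathfrak r')\mathfrak r'_{>0}$. List the minimal primes $Q$ over these images. They have infinitesimal characters, so they are primitive, and $(\gamma P')L(Q)=0$. If $\zeta_0\in\mathcal V(Q)$, then (4.2) implies (3.1), and we have a frame.

Now take a reduction for which Section 5 applies to all these objects, to $\lambda_0$, and to the ideals $I$ and $I(f,K)$.

The simple module $L=F(L_k(\lambda_0))$ has $p$-character $f$ and is killed by $I_k$. By Proposition 9(iii), it is a degeneration of a simple module $M$ killed by $I_k$ whose $p$-character is one of our forms $\xi$. By Lemma 7, $L$ occurs in $M_{y_0}$ for some $y_0$ over $f$. We use the objects chosen for this $y_0$.

Let $y\in W_k$ lie over $f+\sigma$ with $\sigma$ generic, and let $L_1=F(L_k(\lambda))$ be a constituent of $M_y$. We claim that $K_k$ kills $L_k(\lambda)$.

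By (4.2) and Lemma 7(ii), $L_1$ is a $G^S$-degeneration of a constituent of $M_{x_0}$. By Proposition 9, this constituent is $F'(M_0)$, where $M_0$ is simple, has $p$-character $\zeta_0$, and is killed by some $\gamma P'_k$. The module $M_0$ can be graded. Its top component $E_0$ is a simple $\mathfrak l'_k$-module killed by one of the listed ideals $Q_k$. By Lemma 8, $\zeta_0\in\mathcal V(Q)$, so $Q$ belongs to a frame.

By Lemmas 7 and 10, $E_0$ occurs in a limit of conjugates of a typical module $E$. Let $M_1$ be the graded simple quotient of $L(Q)_k\otimes E$. Along the same arc, $M_0$ occurs in the limit of the conjugates of $M_1$, since graded simple modules are determined by their top components. The functor $F'$ commutes with these limits. Hence $F'(M_0)$, and therefore $L_1$, is a $G^S$-degeneration of $F'(M_1)$.

By Lemma 7, $L_1$ occurs in a limit of $hF'(M_1)$ for an arc $h$ in $G^S$. Apply Lemma 12 to $E$ and $h$. Then $L_1$ contributes to some $n_\mu>0$. The factor $\Pi_{f'}/\Pi_f$ is a series in the $e^{-p\alpha}$. So by Lemma 11(ii), the right hand side involves only those $\ell_k(\mu_1)$ with $\mu_1\in\Lambda_K$. Thus $\mu\in\Lambda_K$, which proves the claim.

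We have $I(f,K)_f=K$ by Proposition 2(ii). So the claim shows that $I(f,K)_k$ kills $M_y$. The $N^T$-translates of such points $y$ are dense in $W_k$. By Lemma 7(ii), the ideal kills $M_{y_0}$, and hence $L$. Therefore $K_k$ kills $L_k(\lambda_0)$.

This holds for almost all reductions. So the Harish-Chandra projection of $K$ vanishes at $\lambda_0$, that is, $K\subset P$. ∎

### 6.3. Maximal ideals

For $I=I(f',P')$ put $\Omega=G\bigl(f'+\mathcal V(P')\bigr)$.

**Corollary 13.**

(i) *The ideal $I$ is contained in some primitive ideal $I(f,P)$ with a given $f$ if and only if $f\in\overline\Omega$.*

(ii) *The ideal $I$ is maximal if and only if $P'$ is maximal and $\Omega$ is closed in $\mathfrak g^*$.*

*Proof.* By Lemmas 7 and 8 and Proposition 9(iii), the $p$-characters of simple modules killed by $I_k$ form $\overline\Omega_k$. If $\overline\Omega$ meets $\Xi_f$, then $(I_f)_k$ kills a nonzero module for almost all reductions, so $I_f$ is proper. If $I_f$ is proper, it kills some $L(\lambda)$. Then $I_k$ kills $F(L_k(\lambda))$, so $f\in\overline\Omega$. This proves (i).

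By Lemma 1, $\Omega$ is closed in $\Xi_{f'}$. If it is not closed in $\mathfrak g^*$, its closure meets another stratum $\Xi_f$, and then $I\subset I(f,P)$ for some $P$. This inclusion is strict. Indeed, equality would give the same closure to two disjoint nonempty constructible sets.

If $\Omega$ is closed, then by (i) every primitive ideal containing $I$ has the form $I(f',P'')$. By Proposition 2, such an ideal contains $I$ exactly when $P''$ contains an $R'$-conjugate of $P'$. It equals $I$ exactly when $P''$ is such a conjugate. Claim (ii) follows. ∎

### 6.4. Computing the characters

Write $Q=\operatorname{Ann}L_0$, where $L_0$ is the simple $\mathfrak l'$-module with highest weight $\lambda'$. Let $L(\lambda')$ be the corresponding $\mathfrak r'$-module, for a Borel subalgebra containing $\mathfrak r'_{>0}$. The condition $P'L(Q)=0$ means $P'\subset\operatorname{Ann}L(\lambda')$, which is decided by the Kazhdan–Lusztig order. Let $\operatorname{mult}$ denote the multiplicity in Gelfand–Kirillov dimension $d=\operatorname{GKdim}L_0$.

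**Proposition 14.** *We have $\operatorname{rk}L(Q)_\mu=\operatorname{mult}L(\lambda')_\mu/\operatorname{mult}L_0$.*

*Proof.* The spaces $L(Q)_\mu$ and $L(\lambda')_\mu$ are the images of one Shapovalov matrix over $A$, acting on copies of $A$ and of $L_0$ respectively. Its cokernel $C$ is an equivariant bimodule. We must show that $\operatorname{mult}(C\otimes_AL_0)=\operatorname{rk}C\cdot\operatorname{mult}L_0$.

After reduction, it is enough to compare lengths over the $p$-center at the generic points of the $d$-dimensional components of the support of $L_0$. These points lie in the dense orbit of $\mathcal V(Q)$. Indeed, that orbit has dimension $2d$, and each nilpotent orbit meets the nilradical of a Borel subalgebra in half its dimension.

By Lemma 7, a simple module with such a $p$-character is a degeneration only of its own conjugates among the simple $A_k$-modules. So it satisfies (5.1), by density and equivariance. The required equality of lengths follows. ∎

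Multiplicities of highest weight modules are determined by their characters. Hence both sides of (3.2) are determined by Kazhdan–Lusztig polynomials.

### 6.5. Two examples

Let $G=SL_2\ltimes\mathbb C^2$, whose Lie algebra is the centerless Schrödinger algebra. The forms which are nonzero on $\mathbb C^2$ fall into orbits $\Omega_c$, indexed by the value $c$ of the cubic invariant. For each of them $R'$ is trivial. If $c\ne0$, then $\Omega_c$ is closed and its ideal is maximal. The closure of $\Omega_0$ contains $\mathfrak{sl}_2^*$. So for $f=0$ the trivial torus gives a frame, and $K=0$. Thus the ideal of $\Omega_0$ lies in every primitive ideal coming from $\mathfrak{sl}_2$, compare [BL].

Next adjoin a dilation to the Schrödinger algebra, so that $G$ is the semidirect product of $GL_2$ with the Heisenberg group. Let $f'$ have nonzero central charge. Then $R'=SL_2$. Let $P'$ be the annihilator of the simple module of dimension $n+1$, and let $f=0$, so that $R=GL_2$.

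The orbit of $f'$ has dimension four, so its boundary cannot contain $\mathfrak{gl}_2^*$. Hence the trivial torus violates (3.1). The torus $S=T\cap SL_2$ satisfies (3.1). With $x$ its basic character, (3.2) reads
$$\frac{x^n+x^{n-2}+\dots+x^{-n}}{x^{1/2}-x^{-1/2}}=\sum_{j=0}^{2n+1}\frac{x^{\,n-j-1/2}}{1-x^{-2}}.$$
So $I(f',P')\subset I(0,P)$ exactly when the Casimir element of $\mathfrak{sl}_2$, normalized to act by $(\lambda+1)^2$ on $L(\lambda)$, takes one of the values $(\frac12)^2,(\frac32)^2,\dots,(n+\frac12)^2$ modulo $P$.

### 6.6. On non-algebraic Lie algebras

Theorem 3 determines the closure of each point of $\operatorname{Prim}U(\mathfrak g)$. We have not treated closures of arbitrary infinite sets, or non-algebraic $\mathfrak g$. In those settings the support over the $p$-center can depend on $p$, so Proposition 6 does not transfer directly.
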